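\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Var}{\operatorname{Var}}

\title[Breakdown of Invariant Circles]{Breakdown of Invariant Circles in the Dissipative Standard Family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the critical scenario for the breakdown of invariant circles in the dissipative standard family, for all irrational rotation numbers at once, when the Jacobian is below an absolute constant. The circle is smooth up to a unique critical parameter. At that parameter it still exists, is not $C^1$, is conjugate to the rotation, and satisfies uniform \emph{a priori} bounds. Beyond that parameter it does not exist. The proof conjugates the dynamics on the circle to a one-dimensional map with at most one critical point, which is cubic.
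\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An attracting invariant circle with irrational rotation number is the simplest model of quasi-periodic motion in a dissipative system. When the nonlinearity is increased at fixed rotation number, the circle is eventually destroyed. The problem is to describe how this happens.

For maps of the circle itself, the transition occurs when a cubic critical point appears. Denjoy's theorem covers the maps before the transition. Yoccoz \cite{Yo} proved that the critical map is still conjugate to the rotation, and \'Swi\k{a}tek \cite{Sw} and Herman \cite{He} obtained \emph{a priori} bounds for it. These results hold for every irrational rotation number.

In the early 1980s, Feigenbaum--Kadanoff--Shenker \cite{FKS} and Ostlund--Rand--Sethna--Siggia \cite{ORSS} proposed that dissipative diffeomorphisms of the annulus behave in the same way, although they have no critical points. In their scenario the circle loses its smoothness at a critical parameter, where it is still topologically conjugate to the rotation, and then disappears. The test case is the dissipative standard family; see \cite{Bo}, \cite{Ra} and \cite{CF} for later analysis and numerical evidence.

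Normal hyperbolicity and KAM theory (\cite{HPS}, \cite{CCL}) describe the smooth regime, but not its endpoint. The closest rigorous result that we know of is due to Gaidashev and Yampolsky \cite{GY}. They extended the renormalization of analytic critical circle maps to nearby two-dimensional maps, and showed that maps in the stable set have a critical invariant circle. This concerns rotation numbers of bounded type, with a smallness condition that depends on the type. The scenario does not follow from dissipation alone: Hall \cite{Ha} built a $C^\infty$ annulus diffeomorphism whose attracting circle is a Denjoy counterexample. For irregular invariant circles of specially constructed area-preserving maps, see \cite{Ar}, \cite{AF} and \cite{W}.

Our approach comes from the work of Crovisier, Lyubich, Pujals and Yang \cite{CLPY} on H\'enon-like maps. They replace a long two-dimensional orbit by a one-dimensional mapping scheme, by projecting each passage near the fold at a suitable depth, and then apply one-dimensional distortion theory. They assume Pesin regularity and bounded combinatorics. For invariant circles we can do without both assumptions, and the scheme becomes an actual circle map.

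\subsection{Statement of the Main Theorem}

The {\it dissipative standard map} of $\R/\Z\times\R$ is $(\theta,r)\mapsto(\theta',r')$, where
\begin{equation}\label{eq.std}
r'=br+\Omega-\frac{a}{2\pi}\sin 2\pi\theta,\qquad \theta'=\theta+r'.
\end{equation}
Here $b\in(0,1)$ is the Jacobian, $a\geq0$ and $\Omega\in\R$. An {\it invariant graph} is an invariant set $\{r=r(\theta)\}$ with $r(\cdot)$ continuous. We write $g:\R\to\R$ for the induced map of $\theta$, and $p_n/q_n$ for the convergents of its rotation number.

\begin{mainthm}
There are absolute constants $b_0>0$ and $C\geq1$ with the following property. For every $0<b<b_0$ and every irrational $\omega$, there is $a_c=a_c(b,\omega)$ with $|a_c-1|\leq Cb$ such that:
\begin{enumerate}[i)]
\item For $0\leq a\leq a_c$, exactly one value of $\Omega$ gives an invariant graph of rotation number $\omega$, and this graph is unique. For $a>a_c$, no value does.
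\item For $a<a_c$, the graph is $C^\infty$ and normally hyperbolic. For $a=a_c$, it is Lipschitz but not $C^1$.
\item For all $a\leq a_c$, the dynamics on the graph is topologically conjugate to the rotation by $\omega$.
\item For $a=a_c$, there is a point $c$ such that
\begin{equation}\label{eq.scaling}
\frac1C\leq\frac{|g^{q_{n+1}}(c)-p_{n+1}-c|}{|g^{q_n}(c)-p_n-c|}\leq C\qquad\text{for all } n\geq0.
\end{equation}
\end{enumerate}
\end{mainthm}

\begin{rem}
No arithmetic condition is imposed, and neither $b_0$ nor $C$ depends on $\omega$. We do not treat Jacobians close to $1$. We also do not prove the convergence of the ratios \eqref{eq.scaling} for periodic $\omega$, which is the finer prediction of \cite{FKS} and \cite{ORSS}.
\end{rem}

In the coordinates $x=\theta$, $y=\theta-r$, the map \eqref{eq.std} has the H\'enon form
\begin{equation}\label{eq.F}
F(x,y)=(\varphi(x)-by,\,x),\qquad \varphi(x+1)=\varphi(x)+1+b,
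\end{equation}
with $\varphi(x)=(1+b)x+\Omega-\frac a{2\pi}\sin2\pi x$. Most of our work applies to any $\varphi$ whose derivative has a single nondegenerate well, in the sense of Definition~\ref{def.adm}. Let $\|x\|$ be the distance from $x$ to $\Z$.

\begin{thm}[1D model]\label{thm.model}
For every $A\geq2$ there are $b_0>0$ and $C\geq1$ such that the following holds. Let $0<b<b_0$, let $\varphi$ be $A$-admissible, and let $F$ have an invariant graph with irrational rotation number. Then there are $c\in\R$, $\eps\in[0,1/2]$ and a Lipschitz circle homeomorphism $H$ with $H(c)=0$ such that $f:=H\circ g\circ H^{-1}$ is Lipschitz and
\begin{equation}\label{eq.f}
f'(z)=(\eps+\|z\|^2)\,e^{\chi(z)}\quad\text{a.e.},\qquad \sup|\chi|+\Var\chi\leq C.
\end{equation}
\end{thm}

\begin{thm}[Dichotomy]\label{thm.dich}
In the setting of Theorem~\ref{thm.model}, $g$ is topologically conjugate to a rotation. If $\eps>0$, the graph is normally hyperbolic and as smooth as $\varphi$. If $\eps=0$, the graph is not $C^1$, we have $\varphi'(0)\leq Cb$, and \eqref{eq.scaling} holds.
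\end{thm}

We call the graph {\it critical} when $\eps=0$.

\subsection{Sketch of the Proof}

The map $g$ is only Lipschitz, and its graph has sharp bends all along the orbit of $c$. Distortion therefore cannot be estimated one iterate at a time.

We write the growth of tangent vectors as a tridiagonal determinant and compute it by Gaussian elimination. The times at which the orbit is far from $c$ are eliminated first. The pivot at a given time measures the angle between the incoming curve and the outgoing stable direction, both computed only as far as the next deeper passage. This is an infinitesimal form of the projections at varying depths in \cite{CLPY}. Each pivot is comparable to $\eps+\|x-c\|^2$, provided that the orbit is regular between deeper passages.

Regularity follows from the absence of periodic points: an orbit that passed near $c$ too often would trap an interval. This argument adapts a lemma of Denker, Przytycki and Urba\'nski \cite{DPU} on rational maps. Regularity in turn locates $c$ and $\eps$ more precisely, and the two steps alternate. Similar inductions are used for cocycles over a given rotation in \cite{You} and \cite{Bj}. Viewing the breakdown as an eigenvalue problem goes back to Bohr \cite{Bo}.

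Finally, the pivots define a function $p$ on the circle which is cohomologous to $g'$. The transfer function is the derivative of $H$, and $f'=p\circ H^{-1}$.

\subsection{Notations and conventions}

Circle maps are identified with their lifts, and $\Var$ is the total variation over one period unless a set is specified. We write $x_j:=g^j(x)$ and call the index $j$ a {\it site}.

Constants are chosen in the following order:
$$
A,\qquad C_1:=16A^2,\qquad e^Q:=36C_1,\qquad e^{Q_1}:=2C_1e^Q,\qquad \rho,\qquad b_0.
$$
The number $\rho\leq e^{-Q}/5$ is small in terms of $A$, and $b_0$ is small in terms of all the others. We put $\beta:=b^{1/3}$. The letter $C$ and the symbol $\asymp$ refer to constants that depend only on $A$. Thus $b^we^{Cw}\leq\beta^{2w}$ and $C\beta^w\leq\rho^{2w}$ for all $w\geq1$, which we use without comment.

\section{Precise Definitions}

\subsection{Invariant graphs}

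\begin{defn}\label{def.adm}
A $C^4$ function $\varphi$ as in \eqref{eq.F} is {\it $A$-admissible} if $V:=\varphi'$ satisfies:
\begin{itemize}
\item $\|V\|_{C^3}\leq A$, $V(0)>0$ and $V'(0)=0$;
\item $A^{-1}\leq V(x)/(V(0)+\|x\|^2)\leq A$ for all $x$;
\item if $V(0)\leq1/A$, then $V''\geq1/A$ on $[-1/A,1/A]$.
\end{itemize}
\end{defn}

For \eqref{eq.std} we have $V(x)=1+b-a+2a\sin^2\pi x$. This is admissible, with an absolute $A$, whenever $0\leq a<1+b$.

An invariant graph has the form $\{(x,g^{-1}(x))\}$, where $g$ is an increasing circle homeomorphism with
\begin{equation}\label{eq.g}
g+bg^{-1}=\varphi.
\end{equation}
Both terms on the left are increasing, so all difference quotients of $g$ lie in $[b/A,A]$. Take a limit of $(x_j''-x_j')/(x''-x')$ as $x',x''\to x$. This gives, along every orbit, a positive solution of
\begin{equation}\label{eq.jac}
\xi_{j+1}=V(x_j)\xi_j-b\,\xi_{j-1},\qquad j\in\Z.
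\end{equation}
In particular $V>0$, so \eqref{eq.std} has no invariant graph for $a\geq1+b$. For almost every $x$, this solution is $\xi_j=Dg^j(x)$.

Until the end of Section~\ref{sec.bounds}, $\varphi$ is $A$-admissible and $g$ is a solution of \eqref{eq.g} with irrational rotation number.

\subsection{Pivots}

Let $j\mapsto D(i,j)$ be the solution of \eqref{eq.jac} with $D(i,i)=0$ and $D(i,i+1)=1$. For $j>i$, it is a tridiagonal determinant with diagonal entries $V(x_{i+1}),\dots,V(x_{j-1})$. If $\xi$ is a positive solution, then reduction of order gives
\begin{equation}\label{eq.res}
D(i,j)=b^{-i}\xi_i\xi_jR(i,j),\qquad R(i,j):=\sum_{l=i}^{j-1}\frac{b^l}{\xi_l\xi_{l+1}}.
\end{equation}
Hence $0<D(i,j)\leq A^{j-i-1}$ for $j>i$. The {\it pivot} at the site $k$ with {\it window} $(i,j)\ni k$ is
$$
P(i,k,j):=\frac{D(i,j)}{D(i,k)D(k,j)}>0.
$$
We write $P_w(x):=P(-w,0,w)$, $D^+_s(x):=D(0,s)$, $D_s^-(x):=D(-s,0)$, and
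$$
\tau_s^\pm(x):=\frac{b^{s-1}}{D^\pm_{s-1}(x)D^\pm_s(x)}\qquad(s\geq2).
$$

\begin{lem}\label{lem.pivot}
For $i<0<j$, and any positive solution $\xi$ with $\xi_0=1$,
\begin{gather}
P(i,0,j)=\frac1{R(i,0)}+\frac1{R(0,j)}=V(x)-\sum_{s=2}^{|i|}\tau^-_s(x)-\sum_{s=2}^{j}\tau_s^+(x),\label{eq.series}\\
P(i,0,j)D(0,j)=\frac{D(i,j)}{D(i,0)}=\xi_j\frac{R(i,j)}{R(i,0)}\geq\xi_j.\label{eq.growth}
\end{gather}
In particular, a pivot decreases when its window is enlarged.

Moreover, give the sites of any window $(i,j)$ a total order, called depth, and regard $i$ and $j$ as deeper than all of them. Let $i_k<k<j_k$ be the nearest sites deeper than $k$. Then
\begin{equation}\label{eq.elim}
D(i,j)=\prod_{i<k<j}P(i_k,k,j_k).
\end{equation}
\end{lem}

\begin{proof}
The first equality in \eqref{eq.series}, and \eqref{eq.growth}, follow from \eqref{eq.res}. The same formula gives
$$
\frac1{R(0,s-1)}-\frac1{R(0,s)}=\tau_s^+,\qquad \frac1{R(-s+1,0)}-\frac1{R(-s,0)}=\tau_s^-.
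$$
Since $P(-1,0,1)=V(x)$, we get the series. For \eqref{eq.elim}, split the window at its deepest site and use induction.
\end{proof}

\subsection{Regularity and models}

A point $x$ is {\it $w$-regular} if $D_s^\pm(x)\geq e^{-Q_1s}$ for $1\leq s\leq w$. In that case $\tau_s^\pm(x)\leq b^{s-1}e^{2Q_1s}$ for $2\leq s\leq w$.

Let $n\in\N\cup\{\infty\}$, with the convention $\rho^\infty=0$. Consider a function
$$
\kappa(x)=\eps+\|x-c\|^2,\qquad\rho^{n+1}\leq\eps\leq1/2.
$$
The {\it level} of $x$ is the largest $w\in[1,n]$ such that $w=1$ or $\kappa(x)\leq\rho^w$. Note that $\kappa<1$, and that $\kappa(x)\geq\rho^{w+1}$ if $x$ has finite level $w$. A site is {\it deeper} when the value of $\kappa$ there is smaller. In \eqref{eq.elim}, ties are broken arbitrarily.

\begin{defn}\label{def.model}
The function $\kappa$ is a {\it model of order $n$} if:
\begin{enumerate}[i)]
\item $P_w(x)\leq C_1\kappa(x)+\beta^w$ whenever $w$ is at most the level of $x$;
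\item $P_w(x)\geq\kappa(x)/C_1-\beta^w$ whenever $x$ has finite level $w$ and $\kappa(x)\geq2\rho^{n+1}$.
\end{enumerate}
The model is {\it complete} if ii) holds without the restriction $\kappa(x)\geq2\rho^{n+1}$.
\end{defn}

For any model and any window, we have
\begin{equation}\label{eq.upper}
P(i,k,j)\leq2C_1\kappa(x_k)+\beta^m,\qquad m:=\min(k-i,\,j-k).
\end{equation}
Indeed, let $w$ be the minimum of $m$ and the level of $x_k$. The pivot is at most $P_w(x_k)$, so i) applies. If $w<m$, then $\beta^w\leq\rho^{w+1}\leq\kappa(x_k)$.

\section{Critical Recurrence}

In this section, $\kappa$ is any model of order $n$.

\begin{prop}[Slow recurrence]\label{prop.rec}
\leavevmode
\begin{enumerate}[i)]
\item If $k\neq0$ and $\kappa(x_k)\leq\kappa(x_0)$, then $\kappa(x_0)\geq e^{-Q|k|}$.
\item If $\kappa(x_k)\geq\kappa(x_0)$ for $0<k\leq s$, then $\prod_{k=1}^s\kappa(x_k)\geq e^{-Qs}$. The same holds in backward time.
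\end{enumerate}
\end{prop}

\begin{proof}
For an orbit segment $x_0,\dots,x_m$, put $\kappa_0:=\max(\kappa(x_0),\kappa(x_m))$ and $\kappa_l:=\kappa(x_l)$ for $0<l<m$. Call the segment an {\it excursion} if $\kappa_l\geq\kappa_0$ for all $l$. We claim that every excursion satisfies
\begin{equation}\label{eq.exc}
\kappa_0\kappa_1\cdots\kappa_{m-1}\geq e^{-Qm}.
\end{equation}

Suppose this holds for excursions of length at most $M$. Then i) holds for $|k|\leq M$: use the excursion from $0$ to the nearest site in the direction of $k$ that is at least as deep as $0$. Also ii) holds for $s\leq M$: if $k$ is a deepest site of $(0,s]$, then $[0,k]$ is an excursion, and we repeat the argument on $[k,s]$. The backward statement is symmetric.

So let $x_0,\dots,x_m$ be a shortest excursion violating \eqref{eq.exc}. By the backward form of ii), $\kappa_k\cdots\kappa_{m-1}\geq e^{-Q(m-k)}$ for $0<k<m$. Hence
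\begin{equation}\label{eq.head}
\kappa_0\cdots\kappa_{k-1}\leq e^{-Qk}\qquad\text{for }0\leq k\leq m.
\end{equation}
Let $r:=\max(\|x_0-c\|,\|x_m-c\|)$, which is positive since $g$ has no periodic points. Let $B:=[c-2r,c+2r]$. We may assume that $x_0\in B$. We show by induction that $|g^k(B)|\leq r$ for $1\leq k\leq m$.

Suppose that this holds before time $k$. Since $\|x_l-c\|\geq r$ for $0<l<m$, every $y\in B$ satisfies $\kappa(y_l)\leq4\kappa_l$ for $0\leq l<k$. By \eqref{eq.growth}, for almost every $y\in B$,
$$
Dg^k(y)\leq P(-k,0,k)\,D(0,k),
$$
where the right side is computed along the orbit of $y$. Expand $D(0,k)$ by \eqref{eq.elim}, ordering the sites by the numbers $\kappa_l$. Each end of the window of a site $l>0$ is either $k$, or a site $l'$ with $\kappa(x_{l'})\leq\kappa_l$ and $|l-l'|<m$. In the latter case $\beta^{|l-l'|}\leq\kappa_l$ by i). So by \eqref{eq.upper}, the pivot at $l$ is at most $9C_1\max(\kappa_l,\beta^{k-l})$. The same bound holds for $P(-k,0,k)$, with $l=0$.

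Let $l_0$ be the first $l\geq0$ with $\beta^{k-l}>\kappa_l$, or $l_0=k$ if there is none below $k$. By \eqref{eq.head},
$$
Dg^k(y)\leq(9C_1)^k\,e^{-Ql_0}\beta^{k-l_0}\leq(9C_1e^{-Q})^k\leq1/4.
$$
This completes the induction.

Now $g^m(B)$ has length at most $r$ and contains $x_m$, so it lies in an integer translate of $B$. Thus $g$ has a periodic point, a contradiction.
\end{proof}

\begin{prop}[Regularity between deeper passages]\label{prop.reg}
Let $s\geq1$. If the model is not complete, assume that $s\leq n+1$. If $\kappa(x_k)\geq\kappa(x_0)$ for $0<k<s$, then $D_s^+(x)\geq e^{-Q_1s}$. The same holds for $D_s^-$ in backward time.

If the model is complete, and $\kappa(x_l)\geq\kappa(x_k)>0$ for $i<l<j$, then
\begin{equation}\label{eq.lower}
P(i,k,j)\geq\kappa(x_k)/(2C_1).
\end{equation}
\end{prop}

\begin{proof}
We use induction on $s$, for both time directions together. The case $s=1$ is trivial. Expand $D(0,s)$ by \eqref{eq.elim}, and consider a site $0<k<s$. By Proposition~\ref{prop.rec} i), $\kappa(x_k)\geq e^{-Qk}$. So $x_k$ has finite level $w$. If $s\leq n+1$, then also $\kappa(x_k)\geq2\rho^{n+1}$. In all cases, Definition~\ref{def.model} ii) applies to $x_k$.

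The site $k$ is the deepest in its window, both sides of which are shorter than $s$. By induction, each term $\tau_\sigma^\pm(x_k)$ in the series for its pivot is at most $b^{\sigma-1}e^{2Q_1\sigma}$. The terms with $\sigma\leq w$ also occur in $P_w(x_k)$. Therefore
$$
P(i_k,k,j_k)\geq P_w(x_k)-2\sum_{\sigma>w}b^{\sigma-1}e^{2Q_1\sigma}\geq\frac{\kappa(x_k)}{C_1}-2\beta^w\geq\frac{\kappa(x_k)}{2C_1},
$$
where we used $\kappa(x_k)\geq\rho^{w+1}$. Multiplying over $k$ and applying Proposition~\ref{prop.rec} ii) gives $D(0,s)\geq e^{-Q_1s}$. The same estimate proves \eqref{eq.lower}.
\end{proof}

\section{Locating the Critical Point}

We use the functions $\Pi_w^k$, $0\leq k\leq3$, constructed in Lemma~\ref{lem.jets}. They are defined at $w$-regular points. We have $\Pi_w^0=P_w$, and $\Pi_w^k$ is the $k$th derivative of $P_w$ up to an error $\beta^{2w}$.

\begin{thm}\label{thm.crit}
There is a complete model $\kappa=\eps+\|x-c\|^2$ of some order $N\in\N\cup\{\infty\}$, with $\eps=0$ if and only if $N=\infty$. Moreover, there is $\alpha\in[\frac1{4A},A]$ such that for finite $w$ with $2\leq w\leq N$, the function
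$$
P_w(x)-\eps-\alpha\|x-c\|^2
$$
has supremum norm and variation at most $C\rho^{3w/2}$ on $\{\kappa\leq\rho^w\}$.
\end{thm}

\begin{proof}
In this proof, the constants in $O(\cdot)$ do not depend on $\rho$ or on the step of the induction. We construct numbers $c_n$, $\eps_n>0$ and $\alpha_n$, starting with
$$
c_1:=0,\qquad\eps_1:=\min(V(0),1/2),\qquad\alpha_1:=V''(0)/2.
$$
We stop at the first $n$ with $\eps_n>\rho^{n+1}$. The inductive assertions, for $2\leq w\leq n$, are as follows.
\begin{enumerate}[a)]
\item All points of $W_w:=\{|x-c_{w-1}|\leq2\rho^{w/2}\}$ are $w$-regular.
\item We have $c_w\in W_w$, $\Pi_w^1(c_w)=0$, $\eps_w=P_w(c_w)$ and $2\alpha_w=\Pi^2_w(c_w)$.
\item $|c_w-c_{w-1}|+|\eps_w-\eps_{w-1}|+|\alpha_w-\alpha_{w-1}|=O(\beta^{2w-2})$.
\end{enumerate}

{\it Step 1. The function $\kappa^{(n)}(x):=\max(\eps_n,\rho^{n+1})+\|x-c_n\|^2$ is a model of order $n$.}

For $w=1$, the inequalities of Definition~\ref{def.model} follow from $P_1=V$, admissibility and c). Let $2\leq w\leq n$. Since we did not stop at the first step, $V(0)\leq\rho^2$. By c), $W_w\subset[-1/A,1/A]$. So Lemma~\ref{lem.jets} i) gives
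\begin{equation}\label{eq.convex}
\frac1{2A}\leq\Pi_w^2\leq2A\quad\text{and}\quad|\Pi_w^3|\leq2A\qquad\text{on }W_w.
\end{equation}
Apply Lemma~\ref{lem.jets} ii) for $k=2,1,0$, integrating from $c_w$. We find that
\begin{equation}\label{eq.taylor}
P_w(x)=\eps_w+\alpha_w(x-c_w)^2+E_w(x)\qquad\text{on }W_w,
\end{equation}
where $E_w(c_w)=0$, and the variation of $E_w$ between $c_w$ and $x$ is
$$
O(|x-c_w|^3+\beta^{2w}).
$$
The cubic term is small compared with the quadratic one, because $|x-c_w|\leq4\rho$. By c), replacing $(c_w,\eps_w,\alpha_w)$ by $(c_n,\eps_n,\alpha_n)$ costs $O(\beta^{2w})$, and $\{\kappa^{(n)}\leq\rho^w\}\subset W_w+\Z$. Finally,
$$
\kappa^{(n)}(x)/2\leq\eps_n+\|x-c_n\|^2\leq\kappa^{(n)}(x),
$$
where the first inequality holds if $\kappa^{(n)}(x)\geq2\rho^{n+1}$ or $\eps_n>\rho^{n+1}$. This proves Step 1. It also shows that $\kappa^{(n)}$ is complete if the construction stops at $n$.

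{\it Step 2. The inductive step.}

Suppose that $\eps_n\leq\rho^{n+1}$. For $x\in W_{n+1}$, we have
$$
\kappa^{(n)}(x)\leq5\rho^{n+1}<e^{-Q(n+1)}.
$$
By Proposition~\ref{prop.rec} i), the site $0$ is deeper than all other sites in $[-n-1,n+1]$. By Proposition~\ref{prop.reg}, $x$ is $(n+1)$-regular. This is a), and \eqref{eq.convex} follows for $w=n+1$.

Since $\Pi_n^1(c_n)=0$, Lemma~\ref{lem.jets} iii) gives $|\Pi^1_{n+1}(c_n)|\leq\beta^{2n}$. By \eqref{eq.convex} and Lemma~\ref{lem.jets} ii), the function $\Pi_{n+1}^1$ has a zero $c_{n+1}$ within $5A\beta^{2n}$ of $c_n$. Define $\eps_{n+1}$ and $\alpha_{n+1}$ by b). Then $\eps_{n+1}>0$ since pivots are positive, and c) follows from Lemma~\ref{lem.jets} ii) and iii).

{\it Step 3. Conclusion.}

If the construction stops at $N$, take $(c,\eps,\alpha)=(c_N,\eps_N,\alpha_N)$, except that $\alpha:=1$ if $N=1$. Otherwise, take $N=\infty$ and let $(c,\eps,\alpha)$ be the limit, so that $\eps=0$. Step 1 applies to the limit without change. The last assertion of the theorem follows from \eqref{eq.taylor} and c).
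\end{proof}

From now on, $\kappa$ is the model given by Theorem~\ref{thm.crit}.

\section{1D Reduction}

\subsection{The pivot function}

Let $s^\pm(x)\in\N\cup\{\infty\}$ be the least $s\geq1$ with $\kappa(x_{\pm s})\leq\kappa(x)$. Define
$$
p(x):=P(-s^-(x),\,0,\,s^+(x)),
$$
where an infinite window is understood as a limit. By Proposition~\ref{prop.reg}, we have $D_s^\pm(x)\geq e^{-Q_1s}$ for $s\leq s^\pm(x)$. By Proposition~\ref{prop.rec} i), we have $\beta^{s^\pm(x)}\leq\kappa(x)$. So \eqref{eq.upper} and \eqref{eq.lower} give
\begin{equation}\label{eq.pk}
p(x)\asymp\kappa(x)\qquad\text{whenever }\kappa(x)>0.
\end{equation}

We note that ties are rare. For $k\neq0$, the equality $\kappa(x_k)=\kappa(x)$ means that $x_k-x\in\Z$ or $x_k+x-2c\in\Z$. The first is impossible. The second has exactly two solutions modulo $1$, since $g^k$ is increasing.

\begin{prop}\label{prop.bv}
We have $\Var\log(p/\kappa)\leq C$.
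\end{prop}

\begin{proof}
The set $\{s^\pm\geq s\}$ has at most $2s$ boundary points in the circle. Each $V\circ g^j$ has variation at most $A$, so $\Var D_s^\pm\leq e^{Cs}$. Hence the function $\tau_s^\pm\,\mathbf 1_{\{s^\pm\geq s\}}$ has supremum norm and variation at most $b^{s-1}e^{Cs}$.

Let $S_w$ be the set of points of level $w$. It consists of at most two arcs. On $S_w$ we have $\kappa\geq\rho^{w+1}$, and $s^\pm\geq w$ by Proposition~\ref{prop.rec} i). Thus
$$
p=P_w-\sum_{s>w}\tau_s^-\mathbf 1_{\{s^-\geq s\}}-\sum_{s>w}\tau_s^+\mathbf 1_{\{s^+\geq s\}}\qquad\text{on }S_w.
$$
Put $\kappa_\alpha:=\eps+\alpha\|x-c\|^2$. By Theorem~\ref{thm.crit}, $p-\kappa_\alpha$ has supremum norm and variation at most $C\rho^{3w/2}$ on $S_w$. For $w=1$, this bound follows from $P_1=V$. So the same two quantities for $p/\kappa_\alpha-1$ are at most $C\rho^{w/2-1}$.

Summing over $w$, and including the jumps between consecutive levels, we get $\Var(p/\kappa_\alpha)\leq C$. The ratio $\kappa_\alpha/\kappa$ is monotone in $\|x-c\|$ and lies between $\alpha$ and $1$. The result follows from \eqref{eq.pk}.
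\end{proof}

\subsection{The transfer function}

We discard the countably many orbits that contain $c$ or a tie. For a site $k$, let $(i_k,j_k)$ be its full window, so that $p(x_k)=P(i_k,k,j_k)$. For $m>k$, truncate this window at $m$:
$$
p_k^{(m)}:=P(i_k,\,k,\,\min(j_k,m)).
$$
By \eqref{eq.series} and regularity,
\begin{equation}\label{eq.trunc}
0\leq p_k^{(m)}-p(x_k)\leq\beta^{m-k},
\end{equation}
and the difference vanishes unless $k$ is deeper than all sites in $(k,m]$. Define
$$
\psi(x):=\prod_{k<0}\frac{p(x_k)}{p_k^{(0)}}\in[0,1].
$$

\begin{prop}\label{prop.cohom}
For almost every $x$, we have $\psi(x)>0$ and
\begin{equation}\label{eq.cohom}
g'(x)\,\psi(g(x))=p(x)\,\psi(x).
\end{equation}
Moreover, $\int_0^1(1-\psi)\leq1/10$, and
\begin{equation}\label{eq.psi}
\int_{c-r}^{c+r}(1-\psi)\leq\frac{r^2}{10}\qquad\text{for }\sqrt\eps\leq r\leq1/2.
\end{equation}
If $\eps>0$, then $\psi$ is bounded away from $0$.
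\end{prop}

\begin{proof}
Since $g$ is $A$-Lipschitz, the set where $\|x_{-k}-c\|\leq\beta^{k/4}$ has measure at most $2A^k\beta^{k/4}$. Outside this set, $\beta^k/p(x_{-k})\leq C\beta^{k/2}$. This has two consequences. By Borel--Cantelli,
\begin{equation}\label{eq.sum}
\sum_{k\geq1}\beta^k/p(x_{-k})<\infty\qquad\text{a.e.},
\end{equation}
so $\psi>0$ almost everywhere. Also, the integral over the circle of $1-p(x_{-k})/p^{(0)}_{-k}$ is at most $\beta^{k/5}$, which bounds $\int_0^1(1-\psi)$.

If $|x-c|\leq r$ and $r\geq\sqrt\eps$, then $\kappa(x)\leq2r^2$. The factor of index $-k$ equals $1$ unless $-k$ is deeper than $0$. By Proposition~\ref{prop.rec} i), this requires $e^{-Qk}\leq2r^2$. So the integral in \eqref{eq.psi} is at most
$$
2r^2\sum_{k\geq1}(\beta^{1/5}e^Q)^k\leq r^2/10.
$$
If $\eps>0$, then \eqref{eq.pk} and \eqref{eq.trunc} give $\psi\geq\prod_{k\geq1}(1+C\beta^k/\eps)^{-1}>0$.

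It remains to prove \eqref{eq.cohom}. Take $\xi_j=Dg^j(x)$. Since $\int_0^1Dg^{-k}=1$, for almost every $x$ we have $\xi_{-k}\leq2^k$ for all large $k$. As $b<1/4$, it follows that $R(i,0)\to\infty$ as $i\to-\infty$. By \eqref{eq.growth},
$$
g'(x)=\lim_{i\to-\infty}\frac{D(i,1)}{D(i,0)}.
$$
Expand both determinants by \eqref{eq.elim}. For $i<k<0$, the two pivots at $k$ differ by at most $\beta^{|k|}$, and both are at least $p(x_k)$. By \eqref{eq.sum}, we may pass to the limit factor by factor:
$$
g'(x)=p_0^{(1)}\prod_{k<0}\frac{p_k^{(1)}}{p_k^{(0)}}=p(x)\,\frac{\psi(x)}{\psi(x_1)}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.model}]
Let
$$
\Lambda:=\int_0^1\psi\in[9/10,1],\qquad h(x):=\int_c^x\psi,\qquad H:=h/\Lambda.
$$
Then $H$ is a Lipschitz circle homeomorphism. Integrating \eqref{eq.cohom} gives
$$
f(H(x'))-f(H(x))=\int_x^{x'}p\,H'=\int_{H(x)}^{H(x')}p\circ H^{-1}.
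$$
So $f$ is Lipschitz, with $f'=p\circ H^{-1}$. Variation is unchanged by a homeomorphism. In view of \eqref{eq.pk} and Proposition~\ref{prop.bv}, it suffices to bound the supremum norm and the variation of
$$
\log\frac{\eps+\|x-c\|^2}{\eps+\|H(x)\|^2}.
$$

Write $y=x-c\in[-1/2,1/2]$. On $\{|y|\leq\sqrt\eps\}$ and on $\{|y|\geq1/4\}$, the numerator and the denominator are comparable. Each has boundedly many monotone pieces and varies by a bounded factor.

On $\{\sqrt\eps\leq|y|\leq1/4\}$, we may replace $\|H\|$ by $h$, since the ratio $(\eps+h^2)/(\eps+H^2)$ is monotone in $|h|$ and comparable to $1$. By \eqref{eq.psi}, $|h-y|\leq y^2/10$. Hence $h\asymp y$, and
$$
\left|\frac{d}{dx}\log\frac{\eps+y^2}{\eps+h^2}\right|=\left|\frac{2y}{\eps+y^2}-\frac{2h\psi}{\eps+h^2}\right|\leq C+C\,\frac{1-\psi}{|y|}.
$$
Applying \eqref{eq.psi} on dyadic intervals shows that the integral of the right side is at most $C$.
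\end{proof}

\section{A Priori Bounds}\label{sec.bounds}

\begin{proof}[Proof of Theorem~\ref{thm.dich}]
By Theorem~\ref{thm.1d}, the map $f$ is conjugate to a rotation, and hence so is $g$.

Suppose first that $g$ is $C^1$. By unique ergodicity, and since $\int_0^1Dg^k=1$, we have $Dg^k=e^{o(|k|)}$ uniformly. The normal contraction rate is then $b^ke^{o(k)}$. So the graph is $r$-normally hyperbolic for every $r$, and is as smooth as $\varphi$ by \cite{HPS}. Moreover, $R(0,\infty)<\infty$ along the orbit of $c$, so $P_w(c)\geq1/R(0,\infty)>0$ for all $w$ by \eqref{eq.series}. If $\eps=0$, Definition~\ref{def.model} i) would give $P_w(c)\leq\beta^w$ for all $w$. Hence $\eps>0$.

Conversely, suppose that $\eps>0$. Apply Proposition~\ref{prop.rec} ii) on both sides of the deepest site of $[0,k-1]$. This gives $\prod_{0\leq j<k}\kappa(x_j)\geq\eps e^{-Qk}$. By \eqref{eq.lower} and Proposition~\ref{prop.cohom}, there is $\delta>0$ such that $Dg^k\geq\delta e^{-Q_1k}$ almost everywhere, for all $k\geq1$.

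Let $\xi$ and $\tilde\xi$ be two solutions of \eqref{eq.jac} obtained as limits of difference quotients at the same point $x$, so that $\xi_0=\tilde\xi_0=1$. Then $\xi_{-k},\tilde\xi_{-k}\leq\delta^{-1}e^{Q_1k}$. The Wronskian identity gives
$$
|\xi_1-\tilde\xi_1|=b^k\,|\xi_{-k+1}\tilde\xi_{-k}-\xi_{-k}\tilde\xi_{-k+1}|\leq\delta^{-2}(be^{2Q_1})^k\to0.
$$
So the difference quotients of $g$ converge as both endpoints tend to $x$. This holds at every $x$, and thus $g$ is $C^1$.

Finally, let $\eps=0$. Then $c$ is $w$-regular for all $w$, and $P_w(c)\to0$. By \eqref{eq.series}, $V(c)\leq Cb$, and so $V(0)\leq Cb$. By \eqref{eq.psi}, $|H(x)|\asymp|x-c|$ for all $x$. Therefore \eqref{eq.scaling} follows from the corresponding bound for $f$ in Theorem~\ref{thm.1d}.
\end{proof}

\section{The Parameter Plane}

We return to the family \eqref{eq.std}, and fix an irrational $\omega$. Let $g$ and $\tilde g$ be invariant graphs of rotation number $\omega$ for the parameters $(a,\Omega)$ and $(\tilde a,\tilde\Omega)$. Put $\eta:=\tilde a-a\geq0$. Objects with a tilde refer to $\tilde g$.

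\begin{lem}\label{lem.compare}
We have $|\tilde\Omega-\Omega|\leq\eta/2\pi$ and $\sup|\tilde g-g|\leq C\sqrt\eta$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm.dich} and \eqref{eq.g}, there is a circle homeomorphism $u$ with
$$
u(\theta+\omega)+b\,u(\theta-\omega)=\varphi(u(\theta)),
$$
and there is a similar $\tilde u$. Translate the argument of $\tilde u$ so that $\min(\tilde u-u)=0$. At a point of contact, the two equations give $\tilde\varphi\geq\varphi$. By symmetry, $\tilde\varphi\leq\varphi$ at some point. So $\tilde\varphi-\varphi$ has a zero, which proves the first claim.

The integrals $\int_0^1|\tilde g-g|$ and $\int_0^1|\tilde g^{-1}-g^{-1}|$ both equal the area between the graphs. By \eqref{eq.g}, this area is at most $\eta/(\pi(1-b))$. The second claim follows since $\tilde g-g$ is uniformly Lipschitz.
\end{proof}

\begin{prop}\label{prop.last}
If $g$ is critical, then $\eta=0$.
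\end{prop}

\begin{proof}
Suppose that $\eta>0$. We will find a negative pivot for $\tilde g$. Since $1+b-a\leq Cb$ and $\tilde a<1+b$, we have $\eta\leq Cb$. Let $w$ be the least integer with $\beta^w\leq\eta/10$. Then $w\geq2$ and $\eta<10\beta^{w/2}$. So each factor $e^{Cw}$ below is at most $\eta^{-1/100}$.

Let $x_j:=g^j(c)$, $\tilde x_j:=\tilde g^j(c)$ and $y_j:=\tilde x_j-x_j$. We first show that
\begin{equation}\label{eq.rough}
|y_j|\leq\eta^{1/4}\qquad\text{for }|j|\leq w.
\end{equation}
By Lemma~\ref{lem.compare}, $|\tilde g^j-g^j|\leq\eta^{1/3}$ for $0\leq j\leq w$. This settles the case $j\geq0$. It also shows that $\tilde x_{-j}\in g^{-j}(B)$, where $B:=[c-\eta^{1/3},c+\eta^{1/3}]$.

On $B$ we have $\kappa\leq\eta^{2/3}<e^{-2Qw}$. So all points of $B$ are $2w$-regular, by Propositions~\ref{prop.rec} and~\ref{prop.reg}. Lemma~\ref{lem.green}, applied on $[-2w,0]$, gives
$$
Dg^{-j}\leq e^{Cw}(1+b^wDg^{-2w})\qquad\text{a.e. on }B,\quad 0\leq j\leq w.
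$$
Integrating, we get $|g^{-j}(B)|\leq e^{Cw}(2\eta^{1/3}+b^w)\leq\eta^{1/4}$. This proves \eqref{eq.rough}.

Next, $y_0=0$ and
$$
y_{j+1}-v_jy_j+by_{j-1}=(\tilde\varphi-\varphi)(\tilde x_j)=O(\eta),
$$
where $v_j$ is the average of $V$ between $x_j$ and $\tilde x_j$. Both $v_j$ and $\tilde V(\tilde x_j)$ are within $C\eta^{1/4}$ of $V(x_j)$. Since $c$ is $w$-regular, the determinants $D_s^\pm$ formed with either sequence are at least $\frac12e^{-Q_1s}$ for $s\leq w$. Lemma~\ref{lem.green} for $j<0$, and the recurrence itself for $j>0$, now give
$$
|y_j|\leq\eta\,e^{C(|j|+1)}+b^{w-|j|}e^{Cw}\qquad\text{for }|j|\leq w.
$$
The term $\tau_s^\pm$ involves only sites with $|j|<s$. Hence
$$
|\tilde\tau_s^\pm(c)-\tau_s^\pm(c)|\leq\eta\,b^{s-1}e^{Cs}+b^we^{Cw}\qquad\text{for }2\leq s\leq w.
$$
We have $P_w(c)\leq\beta^w$ and $\tilde V(c)-V(c)=-\eta\cos2\pi c\leq-\eta/2$, since $|c|\leq C\beta^2$. By \eqref{eq.series},
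$$
\tilde P_w(c)\leq\beta^w-\eta/2+\beta\eta+\beta^{2w}<0.
$$
This is impossible, because pivots along an invariant graph are positive.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathcal A$ be the set of $a\geq0$ for which some $\Omega$ gives an invariant graph of rotation number $\omega$. It contains $0$, where $g(x)=x+\omega$, and lies in $[0,1+b)$. By Lemma~\ref{lem.compare}, the value of $\Omega$ and the graph are determined by $a$, and $\Omega$ is bounded. The maps $g$ are uniformly bi-Lipschitz, and both \eqref{eq.g} and the rotation number pass to uniform limits. So $\mathcal A$ is compact.

We claim that if the graph $g$ at $(a,\Omega)$ is not critical, then $a$ is interior to $\mathcal A$ in $[0,\infty)$. By Theorem~\ref{thm.dich} and \cite{HPS}, for nearby parameters the iterates of this graph converge to an invariant graph, which depends continuously on the parameters.

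Replace $\Omega$ by $\Omega+\delta$ with $\delta>0$ small. The map $F$ acts on graphs by $u\mapsto\varphi+\delta-bu^{-1}$. This operation preserves order and sends $g$ to $g+\delta$. So the limit graph is at least $g+\delta$. Since $\omega$ is irrational, the rotation number of the limit is greater than $\omega$. In the same way, $\Omega-\delta$ gives a rotation number less than $\omega$. These strict inequalities persist for nearby $a$, and the claim follows from the intermediate value theorem.

Let $a_c:=\max\mathcal A$. By the claim, $a_c>0$ and the graph at $a_c$ is critical. By Proposition~\ref{prop.last}, no other graph of rotation number $\omega$ is critical. Hence $\mathcal A\cap[0,a_c)$ is open and closed in $[0,a_c)$, and so $\mathcal A=[0,a_c]$. This proves i). The other assertions follow from Theorem~\ref{thm.dich}, where $\varphi'(0)=1+b-a_c$.
\end{proof}

\appendix

\section{Estimates along Regular Orbits}

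This appendix plays the role of the quantitative Pesin theory used in \cite{CLPY}.

\begin{lem}\label{lem.green}
Let $|v_j|\leq A$ for $-w<j<0$. Suppose that the determinants formed with the entries $v_j$ satisfy $D(-s,0)\geq\frac12e^{-Q_1s}$ for $1\leq s\leq w$. If
$$
v_jy_j-y_{j+1}-by_{j-1}=z_j\qquad\text{for }-w<j<0,
$$
then for $-w\leq i\leq0$,
$$
|y_i|\leq e^{C(|i|+1)}|y_0|+b^{w-|i|}e^{Cw}|y_{-w}|+\sum_{-w<j<0}b^{\max(i-j,0)}e^{C(\max(|i|,|j|)+1)}|z_j|.
$$
\end{lem}

\begin{proof}
Both $D(-w,i)$ and $b^iD(i,0)$ solve the homogeneous equation in $i$. Put $Y_i:=D(-w,i)/D(-w,0)$. Variation of constants gives
$$
y_i=Y_iy_0+b^{w+i}\frac{D(i,0)}{D(-w,0)}y_{-w}+\sum_jb^{\max(i-j,0)}\,Y_{\min(i,j)}\,D(\max(i,j),0)\,z_j.
$$
We have $|D(i,0)|\leq e^{C|i|}$. For $i<0$, we also have
$$
Y_i=b^{-|i|}D(i,0)\sum_{|i|<s\leq w}\tau_s^-.
$$
When there is a positive solution, this follows from \eqref{eq.res} and the proof of Lemma~\ref{lem.pivot}. It is an identity between rational functions of the $v_j$, so it holds in general. Hence $|Y_i|\leq e^{C(|i|+1)}$, and the lemma follows.
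\end{proof}

We use the bound on the last sum in two cases. If $|z_j|\leq e^{C(|j|+1)}$, the sum is at most $e^{C'(|i|+1)}$. If $|z_j|\leq b^{w-|j|}e^{Cw}$, it is at most $b^{w-|i|}e^{C'w}$.

\begin{lem}\label{lem.jets}
There are functions $\Pi_w^k$, $0\leq k\leq3$, on the set of $w$-regular points, with $\Pi_w^0=P_w$ and $\Pi_1^k=V^{(k)}$, such that:
\begin{enumerate}[i)]
\item $|\Pi_w^k-V^{(k)}|\leq\beta^2$.
\item If $k\leq2$ and $W$ is an interval of $w$-regular points with $|W|\leq1$, then $\Pi_w^k$ is locally Lipschitz on $W$, and
$$
\int_W\left|(\Pi_w^k)'-\Pi_w^{k+1}\right|\leq\beta^{2w}.
$$
\item If $k\leq2$, then $|\Pi_{w+1}^k-\Pi_w^k|\leq\beta^{2w}$ at $(w+1)$-regular points.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ be $w$-regular. Consider the solutions $(y_j)_{|j|\leq w}$ of
\begin{equation}\label{eq.orbit}
y_{j+1}+by_{j-1}=\varphi(y_j)
\end{equation}
that are close to $(x_j)$. These are orbit segments of $F$, not necessarily on the graph. Since $D(-w,0)\neq0$, they are parameterized by $(t,u):=(y_0,y_{-w})$. Let $\Pi_w(t,u)$ be the series \eqref{eq.series} for the window $(-w,w)$, evaluated on this segment. Define
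$$
\Pi_w^k(x):=\partial_t^k\Pi_w(x,x_{-w}).
$$

Let $\partial$ be a partial derivative in $(t,u)$ of order $1$, $2$ or $3$. We claim that at $(x,x_{-w})$,
\begin{equation}\label{eq.der}
|\partial y_j|\leq
\begin{cases}
e^{C(|j|+1)}&\text{if $\partial$ involves only $t$,}\\
b^{w-|j|}e^{Cw}&\text{if $\partial$ involves $u$.}
\end{cases}
\end{equation}
For $j\leq0$, differentiate \eqref{eq.orbit} and apply Lemma~\ref{lem.green}, using induction on the order. At order $1$, there is no source term. At higher orders, the boundary values vanish, and the source $z_j$ is a sum of bounded multiples of products of lower derivatives of $y_j$. If $\partial$ involves $u$, then so does a factor of each product. So the two cases noted above apply. For $j>0$, the claim follows from the case $j=-1$ and the chain rule, since $y_j$ is a coordinate of $F^j(t,y_{-1})$.

The term $\tau_s^\pm$ is a function of the $y_j$ with $|j|<s$. By regularity, its derivatives of order at most $3$ in these variables are bounded by $b^{s-1}e^{Cs}$. So \eqref{eq.der} gives $|\partial_t^k\tau_s^\pm|\leq b^{s-1}e^{Cs}$, which proves i). It also gives
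\begin{equation}\label{eq.du}
|\partial\Pi_w|\leq b^we^{Cw}\qquad\text{if $\partial$ involves $u$.}
\end{equation}
Almost everywhere on $W$,
$$
(\Pi_w^k)'=\Pi_w^{k+1}+\partial_u\partial_t^k\Pi_w\cdot Dg^{-w}.
$$
Since $\int_WDg^{-w}\leq1$, this proves ii).

Finally, on the family of segments with $y_{-w-1}$ fixed,
$$
\Pi_{w+1}=\Pi_w(t,y_{-w}(t))-\tau^-_{w+1}-\tau^+_{w+1}.
$$
Differentiate in $t$, and use \eqref{eq.du} together with \eqref{eq.der} for the window $w+1$. This proves iii).
\end{proof}

\section{Distortion Theorems for Circle Maps}

The following result is due to Yoccoz, \'Swi\k{a}tek and Herman for smooth maps; see \cite{Yo}, \cite{Sw}, \cite{He} and \cite{dMvS}. We include their argument because our map $f$ has lower regularity.

\begin{thm}\label{thm.1d}
Let $f$ be a Lipschitz circle homeomorphism with irrational rotation number that satisfies \eqref{eq.f}. Then $f$ is conjugate to a rotation. If $\eps=0$, then
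$$
|f^{q_{n+1}}(0)-p_{n+1}|\asymp|f^{q_n}(0)-p_n|,
$$
with constants depending only on the bound in \eqref{eq.f}.
\end{thm}

\begin{proof}
{\it The cross-ratio inequality.} For an interval $T$ divided into consecutive intervals $L$, $M$ and $R$, let
$$
X(T):=\frac{|L|\,|R|}{|L\cup M|\,|M\cup R|}.
$$
We claim that if the intervals $f^i(T)$, $0\leq i<k$, cover the circle with multiplicity at most $m$, then
\begin{equation}\label{eq.cr}
X(f^k(T))\leq C^mX(T).
\end{equation}

Let $f_0$ be a primitive of $\eps+\|z\|^2$. On any $T$, the factors by which $f$ and $f_0$ multiply $X$ differ by at most $\exp(2\operatorname{osc}_T\chi)$. So it suffices to bound the product of the factors for $f_0$.

On every interval, the supremum of $f_0'$ is at most $C$ times its average. So each factor is bounded. We use this for the intervals whose interior contains one of the points $\pm\min(\sqrt\eps,1/2)$, $1/2$ modulo $1$. There are at most $3m$ of them. On $\{\|z\|\leq\sqrt\eps\}$, the variation of $\log f_0'$ is at most $2\log2$. On $\{\sqrt\eps<|z|<1/2\}$, the Schwarzian derivative of $f_0$ is
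$$
\frac{2\eps-4z^2}{(\eps+z^2)^2}<0,
$$
so the factor is at most $1$. This proves \eqref{eq.cr}.

{\it Adjacent intervals are comparable.} Let $G_n:=f^{q_n}-p_n$, and let $I_n(z)$ be the interval between $z$ and $G_n(z)$. Any $q_{n+1}$ consecutive iterates of $I_n(z)$ have disjoint interiors in the circle, and any $2q_{n+1}$ consecutive iterates cover it. Let $X_n(z)$ be the cross-ratio of $I_n(G_n^{-1}z)$, $I_n(z)$ and $I_n(G_nz)$. By \eqref{eq.cr},
$$
X_n(f^iz)\leq CX_n(z)\qquad\text{for }0\leq i\leq2q_{n+1}.
$$

Let $z_*$ minimize $|I_n(z)|$. Then $X_n(z_*)\geq1/4$, and hence $X_n(G_n^{-1}z_*)\geq1/C$. So $J:=I_n(G_n^{-1}z_*)$ satisfies $|J|\leq C|I_n(z_*)|$. For $z\in J$, we have $I_n(z)\subset J\cup I_n(z_*)$, and so $X_n(z)\geq1/C$. Every point enters $J$ within $2q_{n+1}$ iterates. Thus $X_n\geq1/C$ everywhere, that is,
\begin{equation}\label{eq.adj}
|I_n(G_n^{-1}z)|\asymp|I_n(z)|\qquad\text{for all }z\text{ and }n.
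\end{equation}

Suppose that the semiconjugacy to the rotation has a nontrivial fiber, with endpoint $z$. Then one of the two intervals in \eqref{eq.adj} contains the fiber, and the length of the other tends to $0$. This is impossible, so $f$ is conjugate to the rotation.

{\it Scaling at the critical point.} Let $\eps=0$, $\ell:=|I_n(0)|$ and $r:=|I_{n+1}(0)|$. The point $G_{n+1}^{-1}(0)$ lies in $I_n(0)$, and its distance from $0$ is comparable to $r$ by \eqref{eq.adj}. So $r\leq C\ell$.

Let $T$ be divided by the four points $0$, $G_{n+1}^{-1}(0)$, $G_n(0)$, $G_n^2(0)$. Since $|f(z)-f(0)|\asymp|z|^3$ for $|z|\leq1$, we have $X(f(T))\leq C(r/\ell)^3$. The three parts of $G_{n+1}(T)$ have lengths $r$, at most $\ell$, and $|I_n(z)|$, where $z:=G_{n+1}G_n(0)\in I_n(0)$. Since $I_n(G_n^{-1}z)\cup I_n(z)\supset I_n(0)$, \eqref{eq.adj} gives $|I_n(z)|\geq\ell/C$. Hence $X(G_{n+1}(T))\geq r/(C\ell)$.

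By \eqref{eq.cr}, $r/\ell\leq C(r/\ell)^3$. Therefore $r\geq\ell/C$.
\end{proof}

\end{document}
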